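\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem*{question*}{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\Mb}{\overline M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\SO}{SO}

\title{Geodesic planes in regular covers of hyperbolic $n$-manifolds}
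\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study what remains of the theorems of Moore, Ratner and Shah on geodesic $k$-planes in a regular cover, other than $\HH^n$, of a closed hyperbolic $n$-manifold. The answer changes at half the dimension. For $k>n/2$, the fundamental group of every such cover acts ergodically on the space of $k$-planes. For $2\le k\le n/2$, every closed manifold has a cover in which almost every plane is properly immersed, and in which Ratner's theorem fails. We also show that, in every dimension $n\ge3$ and in every such cover, all but countably many hyperplanes are dense.
\end{abstract}

\maketitle

\section{Introduction}

In a closed hyperbolic manifold, the totally geodesic planes of dimension $k\ge2$ are well understood. Almost every one of them is dense, by Moore's ergodicity theorem \cite{Moo}, and the closure of each of them is a properly immersed submanifold, by the theorems of Ratner \cite{Rat} and Shah \cite{Sha}.

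McMullen, Mohammadi and Oh \cite{MMO} extended the second statement to a class of $3$-manifolds of infinite volume, and raised the problem of finding out how far it goes. Further cases were obtained by Benoist--Oh \cite{BO} and, in all dimensions, by Lee--Oh \cite{LO}; see \cite{Oh} for a survey. These works concern geometrically finite manifolds, and use the shape of the limit set to make planes return to a compact set. Degenerate $3$-manifolds are considered in the preprint \cite{Mj}.

The simplest geometrically infinite manifolds, available in every dimension, are the infinite regular covers of closed manifolds. Their limit set is the whole sphere, but their fundamental group may be free of infinite rank, and there is no evident reason for a plane to return at all. We consider the problem in this setting.

\begin{question*}
Let $\Mb\ne\HH^n$ be a regular cover of a closed hyperbolic manifold $M$. Is the closure of a plane in $\Mb$ a submanifold? Does a plane that is dense in $M$ stay dense in $\Mb$?
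\end{question*}

Throughout, $M=\Gamma\backslash\HH^n$ is closed and oriented, $n\ge3$, and $\Mb=N\backslash\HH^n$ for a \emph{nontrivial} normal subgroup $N$ of $\Gamma$. For $2\le k\le n-1$, let $\cP_k$ be the space of oriented geodesic $k$-planes of $\HH^n$, with its invariant volume. A plane is \emph{dense} in $\Mb$ if its $N$-orbit is dense in $\cP_k$. It is \emph{closed} in $\Mb$ if this orbit is locally finite, that is, if its image is a properly immersed submanifold. Our first result locates the dimension at which typical planes change their behavior.

\begin{thmintro}\label{thm:threshold}
Let $M$ be a closed hyperbolic $n$-manifold and $2\le k\le n-1$.
\begin{enumerate}
\item If $k>n/2$, then every nontrivial normal subgroup of $\pi_1(M)$ acts ergodically on $\cP_k$. In particular, almost every $k$-plane is dense in the corresponding cover.
\item If $k\le n/2$, then $M$ has a regular cover $\Mb\neq\HH^n$ in which almost every $k$-plane is closed.
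\end{enumerate}
\end{thmintro}

The closest earlier results are those of Mohammadi--Oh \cite{MO} and Maucourant--Schapira \cite{MS}. They prove that a unipotent group is ergodic for the Burger--Roblin measure when the critical exponent exceeds its codimension in the horospherical group. The same inequality governs Theorem \ref{thm:threshold}. Their theorems, however, assume a finite Bowen--Margulis--Sullivan measure, which infinite regular covers do not have.

\subsection{Planes of small dimension: failure of Ratner's theorem}
Below the threshold, the first part of the question has a negative answer too. This happens over every closed hyperbolic manifold of dimension at least four.

\begin{thmintro}\label{thm:wild}
If $2\le k\le n/2$, then $M$ has a regular cover $\Mb\ne\HH^n$ containing a $k$-plane whose closure is not a properly immersed submanifold. The plane is not closed, and its closure is obtained by adding at most two closed $k$-planes to it.
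\end{thmintro}

\subsection{Hyperplanes: from almost every plane to individual planes}
In codimension one we can say much more than Theorem \ref{thm:threshold}. Call a group of isometries of a hyperplane $P$ \emph{irreducible} if it preserves no proper totally geodesic subspace of $P$.

\begin{thmintro}\label{thm:hyperplanes}
In any regular cover $\Mb\ne\HH^n$ of $M$, all but countably many hyperplanes are dense. More precisely, if a hyperplane $P$ is dense in $M$ but not in $\Mb$, then
\begin{enumerate}
\item the stabilizer of $P$ in $N$ is irreducible, and
\item every accumulation point of the orbit $NP$ is closed in $M$.
\end{enumerate}
If $M$ is arithmetic, or contains no closed hyperplane, then every hyperplane is closed or dense in $\Mb$.
\end{thmintro}

There is no assumption on the deck group. The proof follows a random walk on $\cP_{n-1}$ whose steps lie in $N$, but depend on the current position so that the walk stays in a compact set. We analyze it in three stages: a closing lemma, a gain of dimension, and a spectral gap. This scheme is that of Bourgain--Gamburd \cite{BG} and Lindenstrauss--Mohammadi \cite{LM}. The gain of dimension adapts the multislicing method of B\'enard--He \cite{BH} to position-dependent walks. That expansion on average bounds the essential spectrum is an idea of DeWitt--Dolgopyat \cite{DD}.

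\begin{rem}
Two cases of the question are not settled here. For $n/2<k<n-1$ we treat almost every plane, not every plane. And when $M$ is non-arithmetic and contains a closed hyperplane, we do not show that the countably many exceptions in Theorem \ref{thm:hyperplanes} are closed.
\end{rem}

\subsection*{Outline}
Section \ref{sec:background} fixes the notation and collects estimates on the growth of normal subgroups.

In Section \ref{sec:small} we prove Theorem \ref{thm:wild} and the second part of Theorem \ref{thm:threshold}.

In Section \ref{sec:large} we build the random walk and deduce the first part of Theorem \ref{thm:threshold}.

Section \ref{sec:hyper} contains the proof of Theorem \ref{thm:hyperplanes}.

\section{Spaces of planes and growth of normal subgroups}\label{sec:background}

We use the hyperboloid model in $\R^{n,1}$, with Lorentzian form $\ip{\cdot}{\cdot}$, base point $o=(0,\dots,0,1)$, and Euclidean norm $|z|^2=\ip zz+2\ip zo^2$. Let $G=\SO^\circ(n,1)$. For $g\in G$ put $d(g)=d(o,go)$, so that $\|g^{\pm1}\|=e^{d(g)}$. Let $u(g)\in S^{n-1}$ be the direction of $g^{-1}o$ seen from $o$ (arbitrary if $go=o$), and let $\hat u(g)=(u(g),1)$. The Cartan decomposition gives
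\begin{gather}
\ip{gz}{o}=\sinh d(g)\,\ip{z}{\hat u(g)}+O(|z|),\label{eq:cartan1}\\
|\ip z{\hat u(g)}|\lesssim e^{-d(g)}|gz|,\qquad \dist(z,\R\hat u(g))\le|gz|.\label{eq:cartan2}
\end{gather}

Write $c=n-k$. If $V_x\subset\R^{n,1}$ is the span of $x\in\cP_k$, then $T_x\cP_k=\mathrm{Hom}(V_x^\perp,V_x)$. We set $|\xi|^2=\sum_i|\xi(e_i)|^2$, where $(e_i)$ is a basis of $V_x^\perp$ that is orthonormal for the Lorentzian form. Then $|g\xi|^2=\sum_i|g(\xi(e_i))|^2$. The invariant pseudo-Riemannian metric of $\cP_k$ identifies tangent and cotangent vectors equivariantly.

We use two elementary volume estimates, for a fixed $\varrho\ge1$.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} The planes passing within $\varrho$ of both $o$ and $g^{-1}o$ have volume $\asymp e^{-cd(g)}$. Their boundary spheres pass within $O(e^{-d(g)})$ of $u(g)$.
\item\label{V2} Among the planes passing within $\varrho$ of $o$, those whose boundary sphere passes within $\eps$ of two given points at distance $r$ have volume $\lesssim\eps^c\min(1,\eps/r)^c$.
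\end{enumerate}

Let $\delta_N$ be the critical exponent of $N$. The following theorem is due to Jaerisch \cite{Jae}; the weak inequality is due to Falk--Stratmann \cite{FS}.

\begin{theorem}\label{thm:half}
Every nontrivial normal subgroup $N$ of $\Gamma$ satisfies $\delta_N>(n-1)/2$.
\end{theorem}

Normality also makes the orbit count uniform in the center of the ball.

\begin{lemma}\label{lem:count}
For $s>(n-1)/2$ there is $C_s$ such that, for all $g\in\Gamma$ and $t\ge0$,
\begin{equation}\label{eq:super}
\sum_{h\in\Gamma,\ d(h)\le t}e^{-sd(gh)}\le C_se^{st}e^{-sd(g)}.
\end{equation}
If $s>\delta_N$, then every ball of radius $t$ in $\HH^n$ contains $O_s(e^{st})$ points of $No$.
\end{lemma}

\begin{proof}
Write $d(gh)=d(g)+d(h)-2q$, where $0\le q\le d(h)$. There are $O(e^{(n-1)(i-j)})$ elements $h$ with $\lfloor d(h)\rfloor=i$ and $\lfloor q\rfloor=j$. Summing over $j\le i\le t$ gives \eqref{eq:super}.

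If $s>\delta_N$, then $F(g)=\sum_{\gamma\in N}e^{-sd(\gamma g)}$ is finite and depends only on the coset of $g$. By \eqref{eq:super}, $\sum_{d(h)\le t}F(gh)\le C_se^{st}F(g)$. The cosets $gN$ and $g^{-1}N$ contain the same number $a$ of elements with $d(h)\le t$. Hence $aF(g)\le C_se^{st}F(1)$ and $aF(1)\le C_se^{st}F(g)$, so $a\le C_se^{st}$. This treats balls centered on $\Gamma o$, which is enough since $M$ is compact.
\end{proof}

\section{Planes of small dimension}\label{sec:small}

The covers of this section come from a result on random quotients. Given a finite symmetric generating set $A$ of $\Gamma$ and a normal subgroup $N$, let $W_j$ be the number of words of length $j$ in $A$ that represent an element of $N$, and let $\omega(N)=\limsup W_j^{1/j}$.

\begin{theorem}[Ollivier {\cite[Theorem 2]{Oll}}]\label{thm:ollivier}
If $\Gamma$ is a non-elementary torsion-free hyperbolic group, then it has nontrivial normal subgroups $N$ with $\omega(N)$ arbitrarily close to $\omega(\{1\})$.
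\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(2)]
Fix $(n-1)/2<s<n/2$. Let $D$ be the diameter of $M$, and let $A$ consist of the nontrivial $h\in\Gamma$ with $d(h)\le R$, where $R>2D$. Iterating \eqref{eq:super} gives $\omega(\{1\})\le C_se^{sR}$, so some nontrivial $N$ has $\omega(N)\le2C_se^{sR}$. Every $\gamma$ with $d(\gamma)\le j(R-2D)$ is a product of at most $j$ elements of $A$. Therefore, for $R$ large,
\[
\delta_N\le\frac{sR+\log 2C_s}{R-2D}<\frac n2\le c.
\]
Thus $\sum_{\gamma\in N}e^{-cd(\gamma)}<\infty$. By \ref{V1} and the Borel--Cantelli lemma, almost every plane passes within any given distance of only finitely many points of $No$. Such a plane is closed.
\end{proof}

We keep this cover. To prove Theorem \ref{thm:wild}, we build a geodesic that runs back and forth along a fixed escaping geodesic, and take a random plane through it.

\begin{proof}[Proof of Theorem \ref{thm:wild}]
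Fix $\delta_N<s<c$. Let $(a_t)$ be the translations along a geodesic through $o$, let $K_0\cong\SO(n-1)$ be the pointwise stabilizer of this geodesic, and let $P_0$ be a $k$-plane containing it. Let $J\in G$ be an involution that fixes $o$ and reverses the geodesic. For $y\in G$ put $L_y=\{ya_to\}$. If $m\in K_0$ is Haar-random and $p\in\HH^n$, then
\begin{equation}\label{eq:hit}
\mathbb P\big(d(p,ymP_0)\le\varrho\big)\lesssim_\varrho e^{-c\,d(p,L_y)}.
\end{equation}

The proportion of the sphere of radius $t$ about $o$ that lies within $bt$ of $No$ is $\lesssim e^{s(1+b)t-(n-1)(1-b)t}$. This is summable over $t\in\mathbb N$ for small $b>0$. So some $g\in G$ fixing $o$ satisfies $d(ga_to,No)\ge b|t|-O(1)$ for all $t\in\R$. Put $g_i=gJ^i$, and note that $g_ia_tJ=g_{i+1}a_{-t}$.

The group $N$ is Zariski dense and has full limit set, so the frame flow on $N\backslash G$ is topologically mixing \cite{MS}. The deck group acts cocompactly. Hence there is $l_i$ such that, for every $y\in N\backslash G$, some orbit segment of length at most $l_i$ starts within $e^{-i^2}$ of $y$ and ends within $e^{-i^2}$ of $yJ$. Choose $t_i$ much larger than $l_i+(i+1)^2$. Starting at a large index $i_0$, form the chain that follows $g_ia_t$ for $-t_{i-1}\le t\le t_i$, and then follows such a segment to $g_{i+1}a_{-t_i}$. The first piece is extended to $t=-\infty$.

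A geodesic shadows this chain, with errors that decay exponentially away from the jumps. The rotation errors at the $i$-th turn are $O(e^{-i^2})$, so they are summable. We obtain $y\in G$, times $s_i\to\infty$, elements $\gamma_i\in N$ and $b'>0$ with
\[
d(\gamma_iya_{s_i},g_i)\lesssim e^{-i^2},\qquad d(ya_to,No)\ge b'\min_i|t-s_i|-O(1).
\]

If $p\in No$ projects to the point $ya_to$ of $L_y$, we give $p$ the index $i$ for which $s_i$ is closest to $t$. Call $p$ \emph{remote} if $d(p,ya_{s_i}o)>i$. For some $b''>0$, every remote point satisfies $d(p,L_y)\ge b''(i+|t-s_i|)-O(1)$. Group the points according to $\lfloor t\rfloor$ and apply Lemma \ref{lem:count}. Since $c>s$, the sum of $e^{-c\,d(p,L_y)}$ over the remote points converges. For the same reason, the sum of $e^{-c\,d(p,L_g)}$ over all of $No$ converges.

By \eqref{eq:hit}, we can therefore choose $m$ so that the following holds for every $\varrho$. The plane $P=ymP_0$ passes within $\varrho$ of finitely many remote points, and the planes $P'=gmP_0$ and $P''=gJmP_0$ pass within $\varrho$ of finitely many points of $No$. In particular $P'$ and $P''$ are closed.

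On the ball of radius $i+\varrho+1$ about $o$, the plane $\gamma_iP$ is $O_\varrho(e^{i-i^2})$-close to $P'$ or $P''$, according to the parity of $i$. So if $P$ passes within $\varrho$ of a non-remote point $p$ of large index $i$, then $\gamma_ip$ lies in a finite set. It follows that all but finitely many of the $\gamma\in N$ with $d(o,\gamma P)\le\varrho$ have the form $\beta\gamma_i$, with $\beta$ in a finite set. Hence
\[
\overline{NP}=NP\cup NP'\cup NP''.
\]
The plane $P$ passes near all the points $\gamma_i^{-1}o$, so it is not a translate of $P'$ or $P''$. The preimage in $\HH^n$ of its closure is thus a countable union of $k$-planes that is not locally finite, which proves the theorem.
\end{proof}

\section{Expanding systems and ergodicity}\label{sec:large}

Let $K\subset\cP_k$ be the compact set of planes passing within distance $2$ of $o$. A family of functions $w_\gamma\ge0$ on $\cP_k$, indexed by $\gamma\in N$, defines a walk that moves from $x$ to $\gamma x$ with weight $w_\gamma(x)$. We write $w^j_\gamma(x)$ for the total weight of the $j$-step paths from $x$ with product $\gamma$, and we set
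\[
L\varphi(x)=\sum_\gamma w_\gamma(x)\varphi(\gamma x),\qquad \mu_x^j=\sum_\gamma w^j_\gamma(x)\,\mathrm{Dirac}_{\gamma x}.
\]
Thus $L^j\varphi(x)=\int\varphi\,d\mu^j_x$.

\begin{definition}\label{def:system}
Let $0<\sigma<1\le C_1$. A \emph{$(\sigma,C_1)$-system of step $T$} is a family of smooth functions $w_\gamma\ge0$ supported in $K$, with $w_\gamma=0$ when $d(\gamma)>T$, such that
\begin{enumerate}[label=\textup{(W\arabic*)}]
\item\label{W1} $w_\gamma(x)=w_{\gamma^{-1}}(\gamma x)$ and $\sum_\gamma w_\gamma\le1$;
\item\label{W2} $\sum_\gamma w_\gamma(x)|\gamma\xi|^{-\sigma}\le e^{-\sigma T/2}|\xi|^{-\sigma}$ for all nonzero $\xi\in T_x\cP_k$;
\item\label{W3} $\sum_\gamma\Lip(w^j_\gamma)\le e^{C_1jT}$ for all $j\ge1$.
\end{enumerate}
\end{definition}

The weights $w^j$ satisfy \ref{W1} and \ref{W2} with $jT$ in place of $T$. By \ref{W1}, the operator $L$ is self-adjoint on $L^2(\cP_k)$. Let $\lambda$ be the top of its spectrum. The walk loses mass, and the next result says that the loss can be made negligible compared with the expansion.

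\begin{proposition}\label{prop:system}
Suppose that $\delta_N>c$. There are $\sigma$ and $C_1$ such that, for every $\eps>0$, there exist $(\sigma,C_1)$-systems of arbitrarily large step $T$ with $\lambda\ge e^{-\eps T}$.
\end{proposition}

\begin{proof}
Fix $0<\eta\le1/4$ with $\delta_N(1-2\eta)\ge c(1-\eta)$, and put $\sigma=\eta/4$. Let $\eps'=\eps/4$, $R=\eta T$, $t=(1-2\eta)T$ and $r=e^{-R}$. There are arbitrarily large $T$ for which at least $e^{(\delta_N-\eps')t}$ elements $\beta\in N$ satisfy $t-1\le d(\beta)\le t$. We take such a $T$. Implied constants do not depend on it.

\emph{The steps.} For each such $\beta$, there are $\gtrsim r^{-(n-1)}$ elements $g\in\Gamma$ with $R-O(1)\le d(g)\le R$ such that $g^{-1}o$ makes a definite angle at $o$ with both points $\beta^{\pm1}o$. Let $S\subset N$ be the set of the resulting conjugates $\gamma=g\beta g^{-1}$. It is symmetric. The geodesic $[o,\gamma o]$ passes within bounded distance of $go$ and $g\beta o$. So $T-O(1)\le d(\gamma)\le T$, and $\gamma$ determines $(g,\beta)$ up to $O(1)$ choices. Hence $\#S\gtrsim r^{-(n-1)}e^{(\delta_N-\eps')t}$.

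If the direction of $\gamma o$ lies in a given cap of radius $re^{-q}$, with $0\le q\le T-R$, then $g$ has $O(1)$ possible values. Given $g$, the point $\beta o$ lies in a given ball of radius $\max(t-q,0)+O(1)$. Our choice of $\eta$ ensures that $\delta_N\min(q,t)\ge cq$. So Lemma \ref{lem:count} gives, for every cap $B$ of radius $e^{-T}\le\varrho\lesssim r$,
\begin{equation}\label{eq:caps}
\#\{\gamma\in S: u(\gamma)\in B\}\lesssim e^{2\eps'T}r^{k-1}\varrho^c\,\#S.
\end{equation}

\emph{The weights.} Fix a smooth function $0\le\chi\le1$ supported in $K$, equal to $1$ on the planes within distance $1$ of $o$. Put $a_\gamma(x)=\chi(x)\chi(\gamma x)$ for $\gamma\in S$, and $m=e^{-cT}\#S$. By \ref{V1}, $\sum_\gamma\int a_\gamma\gtrsim m$. Partition $S^{n-1}$ into cells $Q$ comparable to caps of radius $r$, and let $D_Q=\sum_{u(\gamma)\in Q}a_\gamma$. Summing \ref{V2} and \eqref{eq:caps} over dyadic distances gives
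\begin{equation}\label{eq:energy}
\sum_Q\int D_Q^2\lesssim Te^{2\eps'T}m^2r^{k-1}.
\end{equation}
Let $A=e^{3\eps'T}$, and fix a smooth function $0\le\psi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $u(\gamma)\in Q$ put $b_\gamma=\psi\big(D_Q/(Amr^{k-1})\big)$. We define
\[
w_\gamma(x)=\frac{a_\gamma(x)\,b_\gamma(x)\,b_{\gamma^{-1}}(\gamma x)}{CAm}\quad\text{for }\gamma\in S,
\]
and $w_\gamma=0$ otherwise. At a given $x$, each cell carries weight at most $2r^{k-1}/C$, and only the $O(r^{-(k-1)})$ cells near the sphere $\partial x$ contribute. So \ref{W1} holds for a suitable constant $C$. Both $\#S$ and the Lipschitz constants of the $w_\gamma$ are at most $e^{O(T)}$, with an exponent depending only on $n$ once $T$ is large. This gives \ref{W3}.

By \eqref{eq:energy}, each of the two factors $b$ removes at most $O(Te^{-\eps'T}m)$ from $\sum_\gamma\int a_\gamma$. Hence $(L1_K,1_K)\gtrsim1/A$, and $\lambda\ge e^{-\eps T}$ for $T$ large.

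\emph{Expansion.} Let $x\in K$, and let $z\in V_x$ have $|z|=1$. On the sphere $\partial x$, the function $u\mapsto\ip z{(u,1)}$ is affine and has supremum norm $\gtrsim1$. It is therefore $O(r)$ only on a set of relative measure $O(r^{1/2})$. So the $\gamma$ with $|\ip z{\hat u(\gamma)}|\le r$ have total weight $\lesssim r^{1/2}=e^{-2\sigma T}$. For these we use $|\gamma z|\ge e^{-T}$. For the others, \eqref{eq:cartan1} gives $|\gamma z|\gtrsim e^{3T/4}$. Thus $\sum_\gamma w_\gamma(x)|\gamma z|^{-\sigma}\lesssim e^{-3\sigma T/4}$. Applying this to the largest of the vectors $\xi(e_i)$ proves \ref{W2}.
\end{proof}

\begin{lemma}\label{lem:ess}
The essential spectrum of $L$ lies in $[-e^{-\sigma T/2},e^{-\sigma T/2}]$.
\end{lemma}

\begin{proof}
Let $(\varphi_i)$ be a weakly null sequence of unit vectors. We must bound $\limsup|(L\varphi_i,\varphi_i)|$. Consider the norm closure of the compactly supported pseudodifferential operators of order $0$. Modulo compact operators, it is the algebra of continuous symbols on the cosphere bundle that vanish at infinity. So, along a subsequence, $(\mathrm{Op}(b)\varphi_i,\varphi_i)\to\int b\,d\nu$ for all symbols $b$, where $\nu$ is a positive measure of mass at most $1$.

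Let $U_\gamma\varphi=\varphi\circ\gamma$ and $\alpha_\gamma(x,\xi)=(|\gamma\xi|/|\xi|)^{-\sigma}$. Let $B_\gamma$ and $B'_\gamma$ have symbols $(w_\gamma\alpha_\gamma)^{1/2}$ and $(w_\gamma/\alpha_\gamma)^{1/2}$. Modulo compact operators, $B_\gamma^*B'_\gamma$ is multiplication by $w_\gamma$, and \ref{W1} gives $U_\gamma^{-1}B'_\gamma U_\gamma=B_{\gamma^{-1}}$. Hence
\[
|(L\varphi_i,\varphi_i)|\le\sum_\gamma\|B_\gamma\varphi_i\|\,\|B_{\gamma^{-1}}\varphi_i\|+o(1)\le\int\sum_\gamma w_\gamma\alpha_\gamma\,d\nu+o(1),
\]
and \ref{W2} concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(1)]
Here $c\le(n-1)/2<\delta_N$. By Proposition \ref{prop:system} and Lemma \ref{lem:ess}, there is a system for which $\lambda$ is an eigenvalue of finite multiplicity. Let $h$ be an eigenfunction. If $E$ is $N$-invariant, then $1_Eh$ lies in the same eigenspace. So the $N$-saturation of $\{h\ne0\}$ splits into boundedly many invariant sets of positive volume, and $N$ acts ergodically on some set $E$ of positive volume.

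Since $N$ is normal, the $\Gamma$-translates of $E$ are also ergodic, hence equal or disjoint up to null sets. They cover $\cP_k$ by Moore's theorem. Let $\Gamma_1$ be the stabilizer of $E$, and $\tilde E\subset G$ the preimage of $E$. Then $\Gamma_1\backslash\tilde E$ has the same finite volume as $\Gamma\backslash G$. Its indicator is an $\SO^\circ(k,1)$-invariant vector of $L^2(\Gamma_1\backslash G)$. By Moore's theorem again \cite{Moo}, such a vector is $G$-invariant. So $E$ has full measure.
\end{proof}

\section{Orbit closures of hyperplanes}\label{sec:hyper}

From now on $k=n-1$. We identify $\cP_{n-1}$ with the $n$-dimensional quadric $\cP=\{x:\ip xx=1\}$, so that $T_x\cP=x^\perp$, and we use Euclidean distances on it. Since $\delta_N>1$, Proposition \ref{prop:system} provides $\sigma$ and $C_1$. A \emph{system} will mean a $(\sigma,C_1)$-system of large step.

A constant is called \emph{uniform} if it does not depend on the system. This matters because the system is chosen only at the very end. The meaning of ``$j$ large'' may depend on the system.

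\subsection{Non-concentration and a closing lemma}
The first lemma follows Guivarc'h's argument for the regularity of stationary measures \cite{Gui}. Put $\kappa=\sigma/9$.

\begin{lemma}\label{lem:noncon}
For $x\in K$, the $\gamma$ with $d(\gamma)\le jT/4$ have total $w^j(x)$-weight at most $e^{-\sigma jT/4}$. Moreover, there is $\varrho_0>0$, depending on the system, such that for all unit vectors $z\in x^\perp$ and all $e^{-jT}\le\varrho\le\varrho_0$,
\[
\sum_{\gamma:\ |\ip z{\hat u(\gamma)}|\le\varrho}w^j_\gamma(x)\le\varrho^\kappa.
\]
\end{lemma}

\begin{proof}
Let $g_i$ be the product of the first $i$ steps of a path. By \ref{W2} and Markov's inequality, $|g_iz|>e^{iT/4}$ outside a set of paths of weight $e^{-\sigma iT/4}$. Taking $i=j$ gives the first claim.

Fix a large $i\le j$. As $g_ix\in K$, some unit vector $y\in x^\perp$ has $|g_iy|\gtrsim\|g_i\|$. Apply the same inequality from time $i$ on to $g_iy$, and sum over the later times. Outside a set of weight $O(e^{-\sigma iT/8})$, we get
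\[
\|g_l\|\gtrsim\|g_i\|\,e^{(l-i)T/4-iT/8}\qquad\text{for all }i\le l\le j.
\]
Since $|u(g_{l+1})-u(g_l)|\lesssim e^T/\|g_l\|$, this gives $|u(g_j)-u(g_i)|\lesssim e^{T+iT/8}/\|g_i\|$. On the other hand, $|g_iz|>e^{iT/4}$ and \eqref{eq:cartan1} give $|\ip z{\hat u(g_i)}|\gtrsim e^{iT/4}/\|g_i\|$. Hence $|\ip z{\hat u(g_j)}|>1/\|g_i\|\ge e^{-iT}$. Now take the largest $i$ with $e^{-iT}\ge\varrho$.
\end{proof}

By Weil's local rigidity, we may conjugate $\Gamma$ so that its entries lie in a number field \cite{Rag}. If $\Sigma\subset\Gamma$ consists of elements with $d(h)\le\tau$, where $\tau\ge1$, then
\begin{equation}\label{eq:liouville}
\dist(y,\mathrm{Fix}\,\Sigma)\le e^{O(\tau)}\max_{h\in\Sigma}|hy-y|\qquad\text{for all }y\in\R^{n,1}.
\end{equation}
Indeed, the minors of the linear system $(h-1)y=0$, $h\in\Sigma$, have denominators and Galois conjugates of size $e^{O(\tau)}$. The nonzero ones are thus at least $e^{-O(\tau)}$ in absolute value, and Cramer's rule applies.

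Let $Z_j$ be the set of $v\in\cP$ such that the elements of $N$ that fix $v$ and have $d(h)\le2jT$ generate an irreducible group. Equivalently, this group preserves no nonzero spacelike subspace of $v^\perp$. Put $Z=\bigcup_jZ_j$.

Nontrivial elements of $\Gamma$ are loxodromic, so the vectors with bounded orbit under a nontrivial subgroup form a spacelike subspace. Hence, under an irreducible group, every nonzero vector of $v^\perp$ has an unbounded orbit, and the fixed space is $\R v$. Take $v,v'\in Z_j$ with $v'\ne\pm v$, and apply \eqref{eq:liouville} to $y=v$ and the union of the two generating sets. This gives a uniform $C_2$ such that
\begin{equation}\label{eq:sep}
\text{distinct points of $Z_j$ are at distance at least }e^{-C_2jT}.
\end{equation}
Put $r_j=e^{-(C_2+4)jT}$. Given $j_0$, define the closed set
\[
\cD=\{x\in\cP:\ \dist(x,Z_j)\ge r_j\text{ for all }j\ge j_0\}.
\]

\begin{lemma}\label{lem:closing}
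There is a uniform $C_3$ such that, for $j$ large and $x\in\cD$, every ball of radius $e^{-C_3jT}$ has $\mu^j_x$-measure at most $e^{-\sigma jT/3}$.
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $r=e^{-C_3jT}$. Let $\Sigma$ be the set of products $\gamma'^{-1}\gamma$, where $\gamma,\gamma'$ have positive $w^j(x)$-weight and send $x$ into $B$. By \ref{W1}, $w^j_{\gamma'}(x)=w^j_{\gamma'^{-1}}(\gamma'x)$. Replacing $\gamma'x$ by $\gamma x$ and using \ref{W3}, we get
\[
\mu^j_x(B)^2\le\sum_{h\in\Sigma}w_h^{2j}(x)+2re^{C_1jT}.
\]
Each $h\in\Sigma$ moves $x$ by at most $2re^{jT}$. By \eqref{eq:liouville}, $\Sigma$ fixes some $v\in\cP$ with $|v-x|\le re^{O(jT)}$. If $C_3$ is large, this distance is less than $r_j$, so $v\notin Z_j$. Hence $\Sigma$ preserves a nonzero spacelike subspace of $v^\perp$. Among its vectors with $\ip zz=1$, choose one of largest Euclidean norm. Then $|hz|\le|z|$ for all $h\in\Sigma$, and \ref{W2} gives $\sum_{h\in\Sigma}w_h^{2j}(v)\le e^{-\sigma jT}$. We return from $v$ to $x$ with \ref{W3}, and take $C_3$ large.
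\end{proof}

\subsection{Gain of dimension}
We now improve Lemma \ref{lem:closing} to the following statement.

\begin{proposition}\label{prop:flat}
For every $0<\beta<1$ there are uniform $\eta,\epsilon>0$ with the following property. Let $J$ be large, $x\in\cD$ and $\rho=e^{-\eta JT}$. Then every union of at most $\rho^{-(n-\beta)}$ balls of radius $\rho$ has $\mu_x^J$-measure at most $e^{-\epsilon JT}$.
\end{proposition}

We need two projection estimates. Write $\cN_\delta$ for the covering number at scale $\delta$. For a unit vector $e\in\R^n$, let $\pi_e$ and $\pi_e^\perp$ be the orthogonal projections onto $\R e$ and $e^\perp$.

\begin{theorem}[Bourgain \cite{Bou}; see {\cite[Theorem 1]{He}}]\label{thm:bourgain}
Given $0<\alpha<n$ and $\kappa'>0$, there is $\epsilon_B>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit ball of $\R^n$ and $p$ a probability measure on unit vectors. Suppose that $\delta^{-\alpha+\epsilon_B}\le\cN_\delta(A)\le\delta^{-\alpha-\epsilon_B}$, and that for all $\varrho\ge\delta$, all balls $B$ of radius $\varrho$ and all unit vectors $z$,
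\[
\cN_\delta(A\cap B)\le\delta^{-\epsilon_B}\varrho^{\kappa'}\cN_\delta(A),\qquad p\{|z\cdot e|\le\varrho\}\le\delta^{-\epsilon_B}\varrho^{\kappa'}.
\]
Then, for $e$ outside a set of measure $\delta^{\epsilon_B}$, every $A'\subset A$ with $\cN_\delta(A')\ge\delta^{\epsilon_B}\cN_\delta(A)$ satisfies $\cN_\delta(\pi_eA')\ge\delta^{-\alpha/n-\epsilon_B}$.
\end{theorem}

By compactness, a single $\epsilon_B$ serves for all $\alpha$ in a compact subset of $(0,n)$. The second estimate has no gain, but it needs no hypothesis on $A$.

\begin{lemma}\label{lem:sub}
There is $C=C(n,\kappa)$ such that the following holds for small $\zeta>0$, and $\delta$ small in terms of $\zeta$. Let $A$ be a subset of the unit ball, and let $p$ be a measure on unit vectors with $p\{|z\cdot e|\le\varrho\}\lesssim\varrho^\kappa$ for all unit $z$ and all $\varrho\ge\delta$. Then, for $e$ outside a set of measure $2\delta^\zeta$, every $A'\subset A$ with $\cN_\delta(A')\ge\delta^\zeta\cN_\delta(A)$ satisfies
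\[
\cN_\delta(\pi_eA')\ge\delta^{C\zeta}\cN_\delta(A)^{1/n},\qquad\cN_\delta(\pi_e^\perp A')\ge\delta^{C\zeta}\cN_\delta(A)^{(n-1)/n}.
\]
\end{lemma}

\begin{proof}
We may treat $A$ as a set of $\delta$-cubes. Suppose that one of the inequalities fails, with a witness $A'_e$, for $e$ in a set of measure $\delta^\zeta$. Draw $e_1,\dots,e_n$ independently from this set. By Jensen's inequality, $A''=\bigcap_iA'_{e_i}$ has relative size $\gtrsim\delta^{n\zeta}$ with probability $\gtrsim\delta^{n\zeta}$. The probability that some $e_i$ lies within $\delta^{(n+2)\zeta/\kappa}$ of the span of the others is $\lesssim\delta^{(n+1)\zeta}$. So, for some choice, $A''$ is that large and $|\det(e_i)|\ge\delta^{O(\zeta)}$. The product bound and the Loomis--Whitney inequality now give
\[
\cN_\delta(A'')\le\delta^{-O(\zeta)}\prod_i\cN_\delta(\pi_{e_i}A''),\qquad \cN_\delta(A'')^{n-1}\le\delta^{-O(\zeta)}\prod_i\cN_\delta(\pi^\perp_{e_i}A'').
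\]
For $C$ large this is a contradiction.
\end{proof}

To keep track of exponents, we introduce a function $f(\tau,\ell)$ of $\tau,\ell>0$. It is the supremum of the $a\in\R$ for which there is a uniform $\epsilon>0$ with this property: for every system, every $j_0$, all large $\Lambda$ and all $x\in\cD$,
\[
\mu_x^{\lfloor\tau\Lambda/T\rfloor}(E)\le e^{-\epsilon\Lambda}\quad\text{whenever $E$ is a union of at most $e^{a\Lambda}$ balls of radius $e^{-\ell\Lambda}$.}
\]
The function $f$ is nonnegative, and nondecreasing in $\ell$. Lemma \ref{lem:closing} gives
\begin{equation}\label{eq:source}
f(\tau_0,1)\ge a_0,\qquad\text{where }\tau_0=1/C_3,\quad a_0=\sigma\tau_0/4.
\end{equation}

\begin{lemma}\label{lem:step}
Let $0<s\le\ell/(C_1+3)$ and $0\le\alpha\le n$. Suppose that $f(\tau,\ell+t)\ge b+\alpha t$ for all $|t|\le s$. Then $f(\tau+s,\ell)\ge b$. If moreover $\alpha_0\le\alpha\le n-\alpha_0$ for some $\alpha_0>0$, then $f(\tau+s,\ell)\ge b+\epsilon_*s$, where $\epsilon_*>0$ depends only on $n$, $\sigma$ and $\alpha_0$.
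\end{lemma}

\begin{proof}
Fix a small $\zeta>0$, and write $X\lessapprox Y$ for $X\le e^{O(\zeta)\Lambda}Y$. Let $\nu$ and $\nu'$ be the measures at the times corresponding to $\tau$ and $\tau+s$. Then $\nu'=\int\mu_y^j\,d\nu(y)$, where $jT=s\Lambda+O(T)$. Apply the hypothesis to a finite $\zeta$-dense set of values of $t$. We get a uniform $\epsilon_1>0$ such that, if $\nu(F)\ge e^{-\epsilon_1\Lambda}$, then the number $\cN(t)$ of dyadic cubes of side $\asymp e^{-(\ell+t)\Lambda}$ meeting $F$ satisfies
\begin{equation}\label{eq:profile}
\cN(t)\gtrapprox e^{(b+\alpha t)\Lambda}\qquad\text{for }|t|\le s.
\end{equation}
Take $\epsilon$ much smaller than $\epsilon_1$ and $\sigma\zeta s$. Suppose that $E$ is a union of at most $e^{a\Lambda}$ balls of radius $\rho=e^{-\ell\Lambda}$, and that $\nu'(E)>e^{-\epsilon\Lambda}$. We will bound $a$ from below. In this proof, the constants implied by $\lesssim$ may depend on the system and on $\zeta$.

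\emph{Regularization.} By Lemma \ref{lem:noncon} and the pigeonhole principle, there is $t\in[s/5,s]$ such that we lose only a factor $O(\Lambda)$ by keeping the $\gamma$ with $d(\gamma)=t\Lambda+O(T)$. We consider only these $\gamma$. Put $\delta=e^{-t\Lambda}$, $r=\rho/\delta$ and $q=e^{-2\epsilon\Lambda}$.

There is then a set $F$ with $\nu(F)\ge q$ such that each $y\in F$ is sent into $E$ with weight at least $2q$. By dyadic pigeonholing, from the finest scale to the coarsest, we may also assume that $F$ is regular at the scales $r$, $\rho$, $\rho\delta$ and at $O(1/\zeta)$ evenly spaced scales between $\rho$ and $\rho\delta$. This means that, at each of these scales, all the cubes meeting $F$ have comparable $\nu|_F$-measure. Put $\cN_0=\cN(-t)$, $\cN_1=\cN(0)$ and $\cN_2=\cN(t)$.

\emph{Upper bound.} For each $r$-cube $Q$ meeting $F$, choose $x_Q\in F\cap Q$ and put $p_Q(\gamma)=w^j_\gamma(x_Q)$. By \ref{W3}, moving a point by $O(r)$ changes its weights by $O(re^{C_1jT})=o(q)$ in total. Let $m(Q,\gamma)$ be the number of balls of $E$ that meet $\gamma(F\cap Q)$.

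Let $B$ be one of these balls and $y_B\in B\cap\cP$. For each $\gamma$, the set $\gamma^{-1}B$ meets $O(1)$ cubes $Q$. For those cubes, \ref{W1} gives $p_Q(\gamma)\le w^j_{\gamma^{-1}}(y_B)+O(r\Lip w^j_\gamma)$. Summing over $\gamma$, and then over $B$, we obtain
\begin{equation}\label{eq:upper}
\sum_Q\sum_\gamma p_Q(\gamma)\,m(Q,\gamma)\lesssim e^{a\Lambda}.
\end{equation}

\emph{Lower bound.} Fix $Q$, and project $F\cap Q$ along $x_Q$ to the $n$-dimensional space $V=x_Q^\perp$. This changes differences of points by $O(r^2)$, and $r^2\le\rho\delta$. If $p_Q(\gamma)>0$, then $\gamma x_Q\in K$, so $\hat u(\gamma)$ is $O(\delta)$-close to its projection $e_\gamma\in V$. Let $\phi_\gamma=\ip{\cdot}{e_\gamma}$, and let $\psi_\gamma\colon V\to V/\R e_\gamma$ be the quotient map. By \eqref{eq:cartan2}, the part of $F\cap Q$ that $\gamma$ sends into a single ball of $E$ has a $\psi_\gamma$-image of diameter $O(\rho)$ and a $\phi_\gamma$-image of diameter $O(\rho\delta)$. The form is uniformly nondegenerate on $V$. So, by Lemma \ref{lem:noncon}, the directions of both $e_\gamma$ and $\phi_\gamma$ satisfy the hypothesis of Lemma \ref{lem:sub}.

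Give each $\rho$-cube $R\subset Q$ its share of the measure of $F\cap Q$, and each $\gamma$ the weight $p_Q(\gamma)$. Call $(R,\gamma)$ \emph{rich} if $\gamma$ sends a proportion at least $q/2$ of $F\cap R$ into $E$. Rich pairs have total weight at least $q/2$. Apply Lemma \ref{lem:sub} in each $R$, rescaled to unit size. After discarding pairs of total weight $o(q)$, for every rich pair the set $\phi_\gamma(F\cap R\cap\gamma^{-1}E)$ has covering number at least $I$ at scale $\rho\delta$, where
\begin{equation}\label{eq:I}
I\gtrapprox(\cN_2/\cN_1)^{1/n}.
\end{equation}
For $\gamma$ in a set of weight $\gtrsim q$, a proportion $\gtrsim q$ of the cubes $R$ form a remaining rich pair with $\gamma$. Now apply Lemma \ref{lem:sub} in $Q$. For all these $\gamma$ outside a set of weight $o(q)$, we find $\gtrapprox(\cN_1/\cN_0)^{(n-1)/n}$ such cubes whose $\psi_\gamma$-images are separated by a large multiple of $\rho$. Each of them accounts for $\gtrsim I$ balls of $E$, and no ball is counted twice. With \eqref{eq:upper}, this gives
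\begin{equation}\label{eq:lower}
e^{a\Lambda}\gtrapprox \cN_0^{1/n}\cN_1^{(n-1)/n}I\gtrapprox\cN_0^{1/n}\cN_1^{(n-2)/n}\cN_2^{1/n}.
\end{equation}
By \eqref{eq:profile}, $a\ge b-O(\zeta)$. Letting $\zeta\to0$ proves the first claim.

\emph{The gain.} Let $\epsilon_B$ be given by Theorem \ref{thm:bourgain} for $\alpha\in[\alpha_0,n-\alpha_0]$ and $\kappa'=\min(\kappa,\alpha_0)$. Take $\zeta$ much smaller than $\epsilon_Bs$. If $\cN_1\ge e^{b\Lambda}\delta^{-\epsilon_B/4}$ or $\cN_2\ge e^{b\Lambda}\delta^{-\alpha-\epsilon_B/4}$, then \eqref{eq:lower} gives $a\ge b+\epsilon_Bt/(4n)-O(\zeta)$, because $n\ge3$.

Otherwise, \eqref{eq:profile} shows that $\cN_2/\cN_1$ lies between $\delta^{-\alpha+\epsilon_B/2}$ and $\delta^{-\alpha-\epsilon_B/2}$. By regularity and \eqref{eq:profile}, a ball of radius $\rho e^{-t'\Lambda}$, where $0\le t'\le t$, contains a proportion
\[
\lessapprox\cN_1/\cN(t')\lessapprox\delta^{-\epsilon_B/4}e^{-\alpha t'\Lambda}
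\]
of the $\rho\delta$-cubes of $F\cap R$. The measure $p_Q$ has mass at least $q$, so it can be normalized at negligible cost. Thus Theorem \ref{thm:bourgain} applies in each $R$, and improves \eqref{eq:I} to $I\gtrsim\delta^{-\alpha/n-\epsilon_B}$. The first inequality of \eqref{eq:lower} then gives $a\ge b+\epsilon_Bt-O(\zeta)$. In both cases we may take $\epsilon_*=\epsilon_B/(20n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
It is enough to find $\tau,\ell>0$ with $f(\tau,\ell)>(n-\beta)\ell$, and then to take $\Lambda=JT/\tau$ and $\eta=\ell/\tau$. We do so by sliding a lower bound for $f$ towards the coarse scales.

Let $\alpha=n-\beta/2$. Choose $y_0>0$ and a smooth, concave, nondecreasing function $g\le a_0$ on $\R$, with $g(y)=\alpha y$ for $y\le y_0$ and $|g''|\le C$. Let $\alpha_0>0$ be small, let $\epsilon_*$ be given by Lemma \ref{lem:step}, put $v=\epsilon_*/n$, and let $s$ be very small. Consider the assertion
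\[
f(\tau,\ell)\ge g(\ell-p)-e\qquad\text{for all }\ell>0.
\]
By \eqref{eq:source}, it holds for $(\tau,p,e)=(\tau_0,1,0)$. We claim that it passes from $(\tau,p,e)$ to
\[
(\tau+s,\ p-vs,\ e+\alpha_0vs+Cs^2),
\]
as long as $p-vs\ge\alpha_0$. For $\ell\le\alpha_0$ the new bound is negative, so there is nothing to prove. For $\ell>\alpha_0$, apply Lemma \ref{lem:step} to the tangent line at $\ell$ of the old bound, lowered by $Cs^2$. By concavity, the change of $p$ raises the bound by at most $g'(\ell-p)vs$. If $g'(\ell-p)\ge\alpha_0$, this is covered by the gain $\epsilon_*s$. If not, it is covered by the term $\alpha_0vs$.

After at most $1/(vs)$ steps we reach $p\le2\alpha_0$, with $e\le\alpha_0+Cs/v\le2\alpha_0$. For $\ell=y_0+2\alpha_0$ we get $f(\tau,\ell)\ge\alpha y_0-2\alpha_0$. This exceeds $(n-\beta)\ell$ when $\alpha_0$ is small.
\end{proof}

\subsection{Dense orbits}
Let $\cE$ be the span of the eigenfunctions of $L$ whose eigenvalue has modulus greater than $e^{-\sigma T/4}$. It is finite-dimensional by Lemma \ref{lem:ess}. Proposition \ref{prop:flat} turns the $L^2$ decay on $\cE^\perp$ into pointwise decay.

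\begin{lemma}\label{lem:decay}
There is a uniform $\epsilon_0>0$ such that $\sup_{\cD}|L^i\varphi|=O(e^{-\epsilon_0iT})$ for every $\varphi\in C_c^\infty(\cP)$ orthogonal to $\cE$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:flat} with $\beta=\sigma/(5C_1+10)$. Write a large $i$ as $J+j$, with $(C_1+1)j\le\eta J\le(C_1+2)j$. The function $L^j\varphi$ has $L^2$-norm $O(e^{-\sigma jT/4})$. By \ref{W3}, it varies by $O(e^{-jT})$ on balls of radius $\rho=e^{-\eta JT}$. So the set where $|L^j\varphi|>e^{-\sigma jT/8}$ is covered by $O(e^{-\sigma jT/4}\rho^{-n})\le\rho^{-(n-\beta)}$ such balls. Hence, for $x\in\cD$,
\[
|L^i\varphi(x)|=\Big|\int L^j\varphi\,d\mu_x^J\Big|\le e^{-\sigma jT/8}+\|\varphi\|_\infty e^{-\epsilon JT}.\qedhere
\]
\end{proof}

We now choose the system. By Proposition \ref{prop:system}, we can require $\lambda\ge e^{-\eps T}$ with $\eps<\min(\epsilon_0,\sigma/4)$. Let $h$ be an eigenfunction for $\lambda$; it is supported in $K$. By \eqref{eq:sep}, the $3r_j$-neighborhood of $Z_j$ meets $K$ in volume $O(e^{-4njT})$. So we can fix $j_0$ such that $h$ does not vanish almost everywhere on
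\[
\cD'=\{x:\ \dist(x,Z_j)\ge3r_j\text{ for all }j\ge j_0\}\subset\cD.
\]

\begin{proposition}\label{prop:dense}
There are $x_0\in\cD'$ and a neighborhood $U$ of $x_0$ such that every point of $\cD\cap U$ has a dense $N$-orbit.
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\cE$. If $\Omega\subset\cP$ is open and of full measure, then $C_c^\infty(\Omega)$ is dense in $L^2$, so $\Pi$ maps it onto $\cE$.

Take $\varphi\in C^\infty_c(\cP)$ with $\Pi\varphi=h$. By Lemma \ref{lem:decay}, applied to $L\varphi-\lambda\varphi$, the functions $\lambda^{-i}L^i\varphi$ converge uniformly on $\cD$ to a continuous function $\tilde h$. By the same lemma, $\tilde h$ does not depend on the choice of $\varphi$. Since $\lambda^{-i}L^i\varphi\to h$ in $L^2$, we have $\tilde h=h$ almost everywhere on $\cD$. So we can choose $x_0\in\cD'$ and $U$ such that $\tilde h$ has no zero on $\cD\cap U$.

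Suppose that $x\in\cD$ has orbit closure $X\ne\cP$. By Theorem \ref{thm:threshold}, $X$ is a null set. We may therefore choose $\varphi$ supported outside $X$. Then $L^i\varphi(x)=0$ for all $i$, so $\tilde h(x)=0$.
\end{proof}

It remains to remove the Diophantine condition. A point that is too close to some $v\in Z$ can be pushed away from $v$ by the stabilizer of $v$.

\begin{lemma}\label{lem:push}
There is a neighborhood $U'$ of $x_0$ with the following property. If an $N$-invariant set $Y$ meets $U'$, and no point of $Y\cap Z$ is isolated in $Y$, then $Y$ is dense in $\cP$.
\end{lemma}

\begin{proof}
Let $j_1>j_0$ be large, and let $U'$ be the ball of radius $r_{j_1}$ about $x_0$. A point $y\in Y\cap U'$ satisfies $\dist(y,Z_j)\ge2r_j$ for $j_0\le j\le j_1$. We modify $y$ inside $Y$, successively for $j=j_1+1,j_1+2,\dots$

At stage $j$ we do nothing unless $|y-v|<2r_j$ for some $v\in Z_j\setminus Z_{j-1}$. In that case we may assume $y\ne v$, by the hypothesis on $Y$. The orbit of $y$ under the irreducible group attached to $v$ is unbounded, and each generator multiplies the distance to $v$ by at most $e^{2jT}$. So we can move $y$ to a point with $2r_j\le|y-v|\le2r_je^{2jT}$. By \eqref{eq:sep}, every other point of $Z_j$ stays much farther than $2r_j$ from $y$, and its distance to $y$ changes by a factor $1+O(e^{-2jT})$.

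For $j_1$ large, the successive points converge in $U$, and the product of all these factors is at least $1/2$. The limit therefore lies in $\overline Y\cap\cD\cap U$, and Proposition \ref{prop:dense} applies.
\end{proof}

\begin{lemma}\label{lem:derived}
Let $X\subset\cP$ be closed and $N$-invariant, and let $X'$ be its set of accumulation points. Then no point of $X'\cap Z$ is isolated in $X'$.
\end{lemma}

\begin{proof}
Let $v\in X'\cap Z$, and let $N_v$ be its stabilizer. Take $y_i=a_iv+z_i$ in $X$ converging to $v$, with $0\ne z_i\in v^\perp$ and $z_i/|z_i|\to z$. By irreducibility, the null eigenvectors of the nontrivial elements of $N_v$ span $v^\perp$. So some $\gamma\in N_v$ has a contracted null eigenvector that is not orthogonal to $z$. Let $e$ be its expanded null eigenvector, with eigenvalue $\theta>1$. For suitable powers $m_i$, a subsequence of $\gamma^{m_i}y_i$ converges to $v+te$ with $t\ne0$.

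It follows that $X$ contains $v+t\theta^m ge$ for all $m\in\mathbb Z$ and $g\in N_v$. The group $N_v$ is non-elementary, so the vectors $ge$ have infinitely many directions. For every $\varrho>0$, the set $X$ thus has infinitely many points at distance between $\varrho$ and $\theta\varrho$ from $v$, and $X'$ has one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyperplanes}]
By Ratner and Shah \cite{Rat,Sha}, every hyperplane is closed or dense in $M$, and only countably many are closed. Suppose that $\Gamma x$ is dense but $X=\overline{Nx}$ is not all of $\cP$. Since $N$ is normal, $gX$ is a proper closed $N$-invariant set for every $g\in\Gamma$.

Choose $g\in\Gamma$ with $gx\in U'$. If the stabilizer of $x$ in $N$ were not irreducible, then $Y=gNx$ would be disjoint from $Z$. It would be dense by Lemma \ref{lem:push}, which is impossible. This proves (1).

If a point of $X'$ had a dense $\Gamma$-orbit, then some $Y=gX'$ would meet $U'$. It would be dense by Lemmas \ref{lem:derived} and \ref{lem:push}, which is again impossible. This proves (2).

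A point with irreducible stabilizer spans the fixed space of a finite subset of $N$. There are countably many such points, so all but countably many hyperplanes are dense in $\Mb$.

For the last assertion, note that a hyperplane that is closed in $M$ is closed in $\Mb$. If $M$ has no closed hyperplane, then (2) says that every non-dense $N$-orbit is locally finite. Suppose finally that $M$ is arithmetic. The Zariski closure of an irreducible stabilizer is then defined over the field of definition of $\Gamma$, and its identity component is $\SO^\circ(n-1,1)$. By the theorem of Borel and Harish-Chandra it meets $\Gamma$ in a lattice, so the hyperplane is closed in $M$. By (1), every hyperplane that is dense in $M$ is therefore dense in $\Mb$.
\end{proof}

Codimension one is used in Lemmas \ref{lem:closing} and \ref{lem:step}. In higher codimension, the gain of dimension can stop along planes of intermediate dimension, and a finer closing lemma would be needed. Theorem \ref{thm:threshold} suggests the following.

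\begin{question*}
Let $n/2<k<n-1$. Is every $k$-plane that is dense in $M$ also dense in every regular cover $\Mb\ne\HH^n$?
\end{question*}

\end{document}
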